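\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\A}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aff}{\operatorname{Aff}}

\begin{document}
\title{Modular resonance and the integral monodromy of Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{resonance variety, characteristic variety, neighborly partition, Aomoto--Betti number, Milnor fiber}

\begin{abstract}
Let $\A$ be a complex hyperplane arrangement of rank at least three. We show that non-local resonance of $\A$ in degree one, over any field, must involve a flat of bounded size. The neighborly partition of a resonant pair has a polychrome rank-two flat with at most six elements if the characteristic is not two or three, and with boundedly many elements in general. Consequently the Aomoto--Betti number $\beta_p(\A)$ vanishes for every prime $p\geq 7$.

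We apply this to the Milnor fiber $F$. The order of the monodromy on $H_1(F,\Z)$, torsion included, divides a universal constant. Over any field its eigenvalues have order at most five. If the number $n$ of hyperplanes is prime to $30$, then $H_1(F,\Z)\cong\Z^{n-1}$.
\end{abstract}
\maketitle

\section{Resonance and the Milnor fiber}

Let $\A=\{H_1,\ldots,H_n\}$ be an arrangement of linear hyperplanes in $\C^\ell$, with complement $M$. For a field $R$, the Orlik--Solomon algebra $A_R=H^*(M,R)$ has generators $a_1,\ldots,a_n$ in degree one. A weight $\lambda\in R^n$ defines a differential on $A_R$, multiplication by $a_\lambda=\sum\lambda_ia_i$. The weights with $H^1(A_R,a_\lambda)\neq0$ form the degree-one resonance variety. Its multiplicative counterpart is the characteristic variety, the set of ${\bf t}\in(R^*)^n$ for which the rank-one local system with monodromy $t_i$ about $H_i$ has nonzero first cohomology.

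In characteristic zero, resonance is governed by pencils of plane curves \cite{LY,FY}, and their geometry puts strong restrictions on $\A$ \cite{PY}. Falk \cite{F} showed that in positive characteristic resonant weights still give rise to neighborly partitions, but that the components need be neither linear nor disjoint. His analysis applies to every matroid. It leaves open what realizability over $\C$ implies about resonance over $\F_p$, where no pencil is available.

The question matters most for the weight $\sigma=(1,\ldots,1)$. Let $Q$ be the defining polynomial of $\A$, let $F=Q^{-1}(1)$ be the Milnor fiber, and let $h\colon F\to F$ be the monodromy. The \emph{Aomoto--Betti number}
\[
\beta_p(\A)=\dim H^1(A_{\F_p},a_\sigma)
\]
bounds the multiplicity of each eigenvalue of order $p^s$, $s\geq1$, on $H_1(F,\C)$ \cite{CO,PS1}. Papadima and Suciu \cite{PS2} conjectured that in rank at least three no eigenvalue has prime-power order greater than four. For reflection arrangements of such rank, $\beta_p=0$ when $p>3$ \cite{MPP}. Modular resonance is also a source of torsion: Yoshinaga \cite{Y} found an arrangement with $\beta_2\neq0$ and $2$-torsion in $H_1(F,\Z)$.

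The strongest general result is due to Xie, Yu and Zheng \cite{XYZ}, who proved that the eigenvalues on $H_1(F,\C)$ have order at most five. Their proof works with holomorphic one-forms, so it gives no information on torsion or on $\beta_p$. To our knowledge there was no prime $p$ for which $\beta_p$ was known to vanish on all complex arrangements of rank at least three.

\medskip
We prove this vanishing for every $p\geq7$, and we bound the monodromy over the integers. Both results come from a theorem of Sylvester--Gallai type on neighborly partitions.

The paper is arranged as follows. Section~\ref{pairs} recalls the partition attached to a resonant pair. Section~\ref{weights} gives a short proof of a known quadratic inequality for weighted arrangements.

In Section~\ref{small} we prove that every neighborly partition of a complex arrangement of rank at least three has a polychrome flat of bounded size (Theorem~\ref{general}). For resonant pairs in characteristic other than two or three the bound is six (Theorem~\ref{six}). This gives
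\[
\beta_p(\A)=0\quad\text{for all primes } p\geq7.
\]
The difficulty is that one block of the partition may dominate the others. This does not happen in characteristic zero, but it does in Yoshinaga's example. To handle it we weight the dominant block differently from the rest, and use the linear equations of resonance to limit how the remaining hyperplanes can meet.

In Section~\ref{mono} we turn to local systems and to $F$. We show that
\[
\Theta(t)=(t^4-1)(t^2+t+1)(t^4+t^3+t^2+t+1)
\]
annihilates $H_1(F,\Z[1/6])$, and that $h^N$ is the identity on $H_1(F,\Z)$ for an integer $N$ independent of $\A$ (Theorem~\ref{integral}). Section~\ref{examples} contains examples, among them resonant pairs in every characteristic $p\geq5$ that do not lift to characteristic zero.

Two things are not achieved. The prime $p=5$ is left open, so the conjecture of \cite{PS2} remains open for eigenvalues of order five. We also do not decide whether the first characteristic variety is determined by the matroid, the question emphasized in \cite{F}.

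\section{Resonant pairs and their partitions}\label{pairs}

We identify $\A$ with $[n]=\{1,\ldots,n\}$. A \emph{flat} will always mean a flat of rank two. Thus two distinct elements lie in exactly one flat, and two flats share at most one element. Restriction to a generic three-dimensional subspace changes neither the flats nor $\pi_1(M)$. So an arrangement of rank at least three may be regarded as a set of lines in $\P^2$, not all concurrent, whose flats are the intersection points. For a vector $\xi$ and a flat $X$ we write $\xi_X=\sum_{i\in X}\xi_i$.

\begin{definition}
Consider a partition of $[n]$ into at least two blocks. A flat is \emph{polychrome} if it meets more than one block. The partition is \emph{neighborly} if, for every block $B$, every polychrome flat has at least two elements outside $B$.
\end{definition}

A \emph{resonant pair} over a field $R$ is a pair of linearly independent vectors $\lambda,\eta\in R^n$ with $a_\lambda a_\eta=0$. Its \emph{support} is the set of $i$ with $(\lambda_i,\eta_i)\neq(0,0)$. We use the following description.

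\begin{theorem}[{\cite[Section 3]{F}}]\label{falk}
We have $a_\lambda a_\eta=0$ if and only if, for each flat $X$, either the restrictions of $\lambda$ and $\eta$ to $X$ are linearly dependent, or $\lambda_X=\eta_X=0$.
\end{theorem}

In particular a resonant pair remains resonant on its support, and we replace $\A$ by that subarrangement. The \emph{partition of the pair} puts $i$ and $j$ in the same block when $(\lambda_i:\eta_i)=(\lambda_j:\eta_j)$.

\begin{lemma}\label{xi}
For each block $B$ of this partition there is $\xi\in R^n$ such that $\xi_i=0$ exactly when $i\in B$, and $\xi_X=0$ for every polychrome flat $X$. The partition is neighborly.
\end{lemma}

\begin{proof}
Take a nonzero combination $\xi$ of $\lambda$ and $\eta$ that vanishes on $B$, and apply Theorem~\ref{falk}. A polychrome flat $X$ contains an $i$ with $\xi_i\neq0$. Since $\xi_X=0$, it contains a second one.
\end{proof}

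If the polychrome flats are all large, then no flat can be very large.

\begin{lemma}\label{size}
Suppose $\A$ has rank at least three and carries a neighborly partition whose polychrome flats all have at least $m\geq3$ elements. Then every flat $Y$ satisfies $|Y|\leq 2n/m$.
\end{lemma}

\begin{proof}
The complement of $Y$ is nonempty. It does not lie in a single block $B$. If it did, we could choose $i\notin Y$ and $j\in Y-B$, and $j$ would be the only element outside $B$ of the flat spanned by $i$ and $j$.

So there are $i,i'\notin Y$ in different blocks. For $j\in Y$ outside the block of $i$, the flat spanned by $i$ and $j$ is polychrome. It has at least $m-2$ elements outside $Y\cup\{i\}$, and different $j$ give disjoint such sets. There are thus at most $(n-|Y|)/(m-2)$ such $j$. The same holds for $i'$, and every $j\in Y$ is counted for $i$ or for $i'$. Hence $(m-2)|Y|\leq2(n-|Y|)$.
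\end{proof}

\section{Weighted arrangements}\label{weights}

Realizability over $\C$ enters through an inequality of Bogomolov--Miyaoka--Yau type; see \cite{La,BP}. The proof by balanced Hermitian metrics is also not new. It combines the theorem of Kempf and Ness \cite{KN} (compare \cite{Fo}) with the Welch bound, and we recall this approach from work of de Borbon and Panov. We include it in the form we need.

Let $v_1,\ldots,v_n\in\C^3$ be the coefficient vectors of the lines of $\A$. Positive real weights $w_i$, with sum $W$, are called \emph{stable} if $w_i<W/3$ for all $i$ and $w_X<2W/3$ for all flats $X$.

\begin{theorem}\label{ineq}
For stable weights and any set $\cS$ of flats,
\[
\sum_{X\in\cS}\Bigl(3w_X^2-6\sum_{i\in X}w_i^2\Bigr)<2W^2 .
\]
\end{theorem}

\begin{proof}
Consider $\Psi(G)=\sum_iw_i\log(v_i^*Gv_i)$ on positive definite Hermitian matrices $G$ of determinant one. We first show that $\Psi$ attains its minimum.

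Let $G$ run through a sequence leaving every compact set, with eigenvalues $e^{s_1}\geq e^{s_2}\geq e^{s_3}$, so that $s_1-s_3\to\infty$. Passing to a subsequence, we may assume that the orthonormal eigenbases converge. Let $W_j$ be the total weight of those $v_i$ whose first nonzero coordinate in the limit basis is the $j$th. Then
\[
\Psi(G)\geq\sum_jW_js_j-O(1)
=(s_1-s_2)\bigl(W_1-\tfrac13W\bigr)+(s_2-s_3)\bigl(W_1+W_2-\tfrac23W\bigr)-O(1).
\]
By stability both coefficients are positive, so $\Psi(G)\to\infty$.

Give $\C^3$ the inner product that minimizes $\Psi$, and let $P_i$ be the orthogonal projection onto $\C v_i$. The first variation of $\Psi$ vanishes, which says that $\sum w_iP_i=\frac W3I$. Put $c_{ij}=\tr(P_iP_j)$. Then $c_{ij}\geq0$, $c_{ii}=1$, and $\sum_{i,j}w_iw_jc_{ij}=W^2/3$.

For a flat $X$, the Hermitian operator $\sum_{i\in X}w_iP_i$ has rank two and trace $w_X$. Hence $\sum_{i,j\in X}w_iw_jc_{ij}\geq w_X^2/2$. A pair of distinct elements lies in only one flat, so
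\[
\frac{W^2}3\geq\sum_iw_i^2+\sum_{X\in\cS}\Bigl(\frac{w_X^2}2-\sum_{i\in X}w_i^2\Bigr).\qedhere
\]
\end{proof}

The next estimate is derived in \cite{XYZ} from Hirzebruch's inequality.

\begin{corollary}\label{squares}
If $\A$ has rank at least three, then $\sum_{|X|\geq6}|X|^2<n^2$.
\end{corollary}

\begin{proof}
We may assume $n\geq6$. If every flat has fewer than $2n/3$ elements, take $w_i=1$ in Theorem~\ref{ineq} and use $3m(m-2)\geq2m^2$ for $m\geq6$.

Otherwise some flat $Y$ has $|Y|\geq2r$, where $r=n-|Y|\geq1$. Counting pairs outside $Y$ gives $\sum_{X\neq Y}(|X|-1)(|X|-2)\leq r^2$. Since $m^2\leq2(m-1)(m-2)$ for $m\geq6$, the sum in question is at most $|Y|^2+2r^2$. This is less than $(|Y|+r)^2$.
\end{proof}

\section{Small polychrome flats}\label{small}

In this section $\A$ has rank at least three and carries a neighborly partition. Sums over $X$ run over the polychrome flats. Given a block $B$, let $B'$ be its complement, and put
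\[
n_0=|B|,\qquad n_1=|B'|,\qquad a_X=|X\cap B|,\qquad b_X=|X\cap B'|.
\]
We omit the subscript $X$ when there is no ambiguity. Always $b\geq2$. Counting pairs of elements gives
\begin{equation}\label{count}
\sum_Xab=n_0n_1,\qquad \sum_Xb(b-1)\leq n_1^2 .
\end{equation}
More generally, let $n_\alpha$ be the size of the block $\alpha$, and let $m_{X,\alpha}$ be the size of its intersection with $X$. Then $\sum_Xm_{X,\alpha}m_{X,\gamma}=n_\alpha n_\gamma$ for $\alpha\neq\gamma$. Therefore
\begin{equation}\label{blocks}
n^2-\sum_X|X|^2=\sum_\alpha\Bigl(n_\alpha^2-\sum_Xm_{X,\alpha}^2\Bigr).
\end{equation}

\subsection*{Arbitrary partitions}
We use the complex Szemer\'edi--Trotter theorem \cite{T,Z}. It provides a constant $C$ such that, for $j\geq2$, any $n$ lines in $\P^2(\C)$ have at most $C(n^2/j^3+n/j)$ points of multiplicity at least $j$.

\begin{theorem}\label{general}
There is an absolute constant $m_0$ such that every neighborly partition of a complex arrangement of rank at least three has a polychrome flat with fewer than $m_0$ elements.
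\end{theorem}

\begin{proof}
Take an integer $m_0\geq\max(96C,3)$, and suppose that every polychrome flat has at least $m_0$ elements. The flats with $j\leq|X|<2j$ contribute at most $4C(n^2/j+nj)$ to $\sum|X|^2$. By Lemma~\ref{size} it suffices to sum over the values $j=2^im_0\leq2n/m_0$. This gives
\[
\sum_X|X|^2\leq\frac{24Cn^2}{m_0}\leq\frac{n^2}4 .
\]
Let $B$ be a largest block. By \eqref{blocks}, $nn_0\geq\sum n_\alpha^2\geq\frac34n^2$, so $n_0\geq\frac34n$. Since $b\geq2$, \eqref{count} gives $\sum b^2\leq2n_1^2$. By the Cauchy--Schwarz inequality,
\[
n_0^2n_1^2\leq\sum a^2\sum b^2\leq\tfrac12n^2n_1^2 .
\]
This contradicts $n_0^2\geq\frac9{16}n^2$.
\end{proof}

\subsection*{Partitions of resonant pairs}
For the partition of a resonant pair we can be explicit. The additional information is in the next lemma. Put
\[
g(b)=\begin{cases}4&\text{if }b\in\{2,3,4\},\\0&\text{if }b\geq5.\end{cases}
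\]

\begin{lemma}\label{signs}
Let $B$ be a block of the partition of a resonant pair with support $\A$, over a field of characteristic other than $2$ or $3$. Then $\sum_Xg(b)\leq n_1^2$.
\end{lemma}

\begin{proof}
Take $\xi$ as in Lemma~\ref{xi}. For $i,j\in B'$, let $\kappa_{ij}$ be $1$ if $\xi_i=\xi_j$, $-1$ if $\xi_i=-\xi_j$, and $0$ otherwise. If $N_c$ is the number of $i$ with $\xi_i=c$, then
\[
\sum_{i,j\in B'}\kappa_{ij}=\sum_{\{c,-c\},\ c\neq0}(N_c-N_{-c})^2\geq0 .
\]
So the nonnegative numbers $1-\kappa_{ij}$ have sum at most $n_1^2$.

It remains to see that the ordered pairs in $X\cap B'$ contribute at least $g(b)$ to this sum. The values of $\xi$ on $X\cap B'$ are nonzero and add up to zero. If $b=2$ they are opposite, and the contribution is $4$. If $b=3$ or $4$ they are not all equal, because of the characteristic. Then at least four ordered pairs have $1-\kappa_{ij}\geq1$.
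\end{proof}

We also need a numerical fact.

\begin{lemma}\label{numerical}
Let $\rho>1$. Put $\mu=0$ if $\rho\leq14/5$, and $\mu=3/4$ otherwise. Then
\[
T=3a(a-2)+\tfrac43\rho^2b(b-2)-\tfrac{14}9\rho ab+\mu\bigl(\rho^2g(b)-\rho ab\bigr)\geq0
\]
for all integers $a\geq0$ and $b\geq2$ with $a+b\geq7$.
\end{lemma}

\begin{proof}
Suppose first that $\rho\leq14/5$.
\begin{itemize}
\item If $b=2$, then $a\geq5$, and $T=a\bigl(3(a-2)-\frac{28}9\rho\bigr)\geq a\bigl(9-\frac{392}{45}\bigr)>0$.
\item If $a\leq2$, then $b\geq5$, and
\[
T\geq-3+\rho b\bigl(\tfrac43\rho(b-2)-\tfrac{28}9\bigr)\geq-3+5\cdot\tfrac89>0 .
\]
\item If $a,b\geq3$, then $(1-\frac2a)(1-\frac2b)\geq\frac16$, since $a$ or $b$ is at least $4$. By the inequality of arithmetic and geometric means, the first two terms of $T$ add up to at least $4\rho ab/\sqrt6$. Finally $4/\sqrt6>14/9$.
\end{itemize}
Now suppose that $\rho>14/5$, so that
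\[
T=3a(a-2)+\rho^2\bigl(\tfrac43b(b-2)+\tfrac34g(b)\bigr)-\tfrac{83}{36}\rho ab .
\]
Note that $3a(a-2)\geq\frac95a^2$ when $a\geq5$.
\begin{itemize}
\item If $b=2$, then $T\geq\frac95a^2+3\rho^2-\frac{83}{18}a\rho\geq0$, because $2\sqrt{27/5}>4.64>\frac{83}{18}$.
\item If $b=3$ and $a\geq5$, then $T\geq\frac95a^2+7\rho^2-\frac{83}{12}a\rho\geq0$, because $2\sqrt{63/5}>7>\frac{83}{12}$.
\item If $b=3$ and $a=4$, then $T=24+7\rho^2-\frac{83}3\rho$. This is positive at $\rho=14/5$ and increasing from there on.
\item If $b\geq4$, the coefficient of $\rho^2$ is at least $\frac45b^2$. Put $z=\rho b\geq56/5$. Then $6a\leq\frac{15}{28}az$, and $\frac{83}{36}+\frac{15}{28}<3$. Hence $T\geq3a^2-3az+\frac45z^2\geq0$.\qedhere
\end{itemize}
\end{proof}

\begin{theorem}\label{six}
Let $(\lambda,\eta)$ be a resonant pair over a field of characteristic other than $2$ or $3$. Suppose its support is a complex arrangement of rank at least three. Then its partition has a polychrome flat with at most six elements.
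\end{theorem}

\begin{proof}
Suppose that every polychrome flat has at least seven elements.

\emph{A dominant block.} By Corollary~\ref{squares}, the left side of \eqref{blocks} is positive. So there is a block $B$ with $\sum a^2<n_0^2$. Put $s=\sum b^2/n_1^2$. From \eqref{count} and the Cauchy--Schwarz inequality we get $\sum a^2\geq n_0^2/s$, and hence $s>1$. Then
\[
0<n^2-\sum_X(a+b)^2=\Bigl(n_0^2-\sum a^2\Bigr)-(s-1)n_1^2\leq(s-1)\Bigl(\frac{n_0^2}s-n_1^2\Bigr).
\]
Therefore $\rho=n_0/n_1>1$.

\emph{Stable weights.} Give weight $1$ to the elements of $B$ and weight $\frac23\rho$ to those of $B'$. The total weight is $W=\frac53n_0$. Since $n_0>n_1\geq2$, each weight is at most $n_0/3$, which is less than $W/3$.

Let $Y$ be any flat. By Lemma~\ref{size}, $|Y\cap B|\leq\frac27n<\frac47n_0$. In particular there is an element $i\in B-Y$. For each $j\in Y\cap B'$, the flat spanned by $i$ and $j$ is polychrome. It therefore contains a second element of $B'$, which lies outside $Y$. Different $j$ give different such elements, so $|Y\cap B'|\leq n_1/2$. Thus
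\[
w_Y<\tfrac47n_0+\tfrac13n_0<\tfrac23W,
\]
and the weights are stable.

\emph{The contradiction.} Apply Theorem~\ref{ineq} to the set of polychrome flats:
\[
\sum_X\Bigl(3a(a-2)+\tfrac43\rho^2b(b-2)+4\rho ab\Bigr)<\tfrac{50}9n_0^2 .
\]
By \eqref{count} we have $n_0^2=\rho\sum ab$. So this reads
\[
\sum_X\Bigl(3a(a-2)+\tfrac43\rho^2b(b-2)-\tfrac{14}9\rho ab\Bigr)<0 .
\]
Since $\rho^2n_1^2=\rho\sum ab$, Lemma~\ref{signs} reads
\[
\sum_X\bigl(\rho^2g(b)-\rho ab\bigr)\leq0 .
\]
Add $\mu$ times the second inequality to the first, with $\mu$ as in Lemma~\ref{numerical}. The result is a negative sum of terms $T$, all of which are nonnegative by that lemma.
\end{proof}

It follows that large flats can be ignored in the usual test for nonresonance.

\begin{corollary}\label{nonres}
Let $\A$ be a complex arrangement of rank at least three, and let $R$ be a field of characteristic other than $2$ or $3$. Let $\lambda\in R^n$ have no zero entry. If $\lambda_X\neq0$ for all flats with $3\leq|X|\leq6$, then $H^1(A_R,a_\lambda)=0$.
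\end{corollary}

\begin{proof}
Otherwise $\lambda$ belongs to a resonant pair with support $\A$. Each polychrome flat of its partition has $|X|\geq3$ and $\lambda_X=0$. This contradicts Theorem~\ref{six}.
\end{proof}

Taking $\lambda=\sigma$, so that $\lambda_X=|X|$, we obtain our main result on modular resonance.

\begin{corollary}\label{beta}
If $\A$ is a complex arrangement of rank at least three, then $\beta_p(\A)=0$ for every prime $p\geq7$.
\end{corollary}

\section{Characteristic varieties and monodromy}\label{mono}

We continue to assume that $\A$ has rank at least three. Let $\pi=\pi_1(M)$, and let $U\subset\P^2$ be the complement of the associated lines. Then $\pi_1(U)$ is the quotient of $\pi$ by a central subgroup.

Each flat $X$, with $m$ elements, has a \emph{local group}. This is a subgroup of $\pi$, defined up to conjugacy. It is generated by meridians $\gamma_1,\ldots,\gamma_m$ of the hyperplanes of $X$, and the product $z_X=\gamma_1\cdots\gamma_m$ is central in it.

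\subsection*{Affine representations}
Let $\Aff(k)$ be the group of maps $u\mapsto cu+d$, $c\neq0$, of a field $k$. An element with $c\neq1$ has a unique fixed point. Its centralizer is the stabilizer of that point, an abelian group.

The next proof uses the Hodge index theorem in the manner of Nori's weak Lefschetz theorem \cite{N}. It takes the place of the argument with one-forms in \cite{XYZ}.

\begin{theorem}\label{affine}
Let $k$ be a finite field and $\varphi\colon\pi\to\Aff(k)$ a homomorphism whose image contains all translations. Suppose that every meridian maps to an element with $c\neq1$. Then some flat with at most five elements has a local group with nonabelian image.
\end{theorem}

\begin{proof}
The image $\Gamma$ of $\varphi$ has trivial center, so $\varphi$ factors through $\pi_1(U)$. Let $\cS$ be the set of intersection points whose local groups have nonabelian image, and suppose that they all have multiplicity at least six. Let $Y$ be the blow-up of $\P^2$ at $\cS$, and let $D\subset Y$ be the strict transform of the union of the lines. By Corollary~\ref{squares},
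\[
D^2=n^2-\sum_{X\in\cS}|X|^2>0 .
\]

Let $q\colon Z\to Y$ be the normal branched cover that extends the $\Gamma$-cover of $U$. For $z\in q^{-1}(D)$, the stabilizer $\Gamma_z$ is the image of the local fundamental group of $U$ near $q(z)$. This image is abelian. Indeed, at $q(z)$ either $Y-U$ is smooth, or $D$ crosses an exceptional curve transversally, or we have an intersection point outside $\cS$. Moreover $\Gamma_z$ contains the image of a meridian. So $\Gamma_z$ fixes exactly one point $e(z)\in k$.

The map $e\colon q^{-1}(D)\to k$ is $\Gamma$-equivariant. It is locally constant, because $\Gamma_{z'}\subseteq\Gamma_z$ for $z'$ near $z$. Hence $q^*D=\sum_{u\in k}D_u$, where the $D_u$ are Cartier divisors with disjoint supports, permuted transitively by $\Gamma$. It follows that $D_u^2=|\Gamma|D^2/|k|>0$, while $D_u\cdot D_{u'}=0$ for $u\neq u'$. On a resolution of $Z$ this contradicts the Hodge index theorem.
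\end{proof}

We obtain a multiplicative analogue of Corollary~\ref{nonres}, valid in every characteristic.

\begin{corollary}\label{charvar}
Let $R$ be any field, and let ${\bf t}\in(R^*)^n$ lie in the first characteristic variety, with $t_i\neq1$ for all $i$. Then $\prod_{i\in X}t_i=1$ for some flat $X$ with $3\leq|X|\leq5$.
\end{corollary}

\begin{proof}
Suppose not. The elements $t_i$, $t_i-1$, and $\prod_{i\in X}t_i-1$ for $3\leq|X|\leq5$, together with their inverses, generate a ring that has a finite residue field. The rank of the Alexander matrix cannot increase under specialization. So we may assume that $R$ is a finite field, and then that it is generated by the $t_i$.

A nonzero class in $H^1$ gives a homomorphism $\pi\to\Aff(R)$ with linear part ${\bf t}$ and no common fixed point. Its image is nonabelian. So the translations in the image form a nonzero group stable under all the $t_i$, and this group must be all of $R$. Theorem~\ref{affine} now provides a flat $X$, with $|X|\leq5$, whose local group has nonabelian image. Then $|X|\geq3$, and the central element $z_X$ has linear part $1$. This is a contradiction.
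\end{proof}

\subsection*{The first homology of the Milnor fiber}
Let $\nu\colon\pi\to\Z$ send every meridian to $1$, so that $\pi_1(F)=\ker\nu$. Fix a meridian $\gamma_0$. Conjugation by $\gamma_0$ makes $H=H_1(F,\Z)$ a module over $\Lambda=\Z[t^{\pm1}]$, with $t$ acting as $h_*^{\pm1}$. The group $H$ is finitely generated, and $t^n=1$ on $H$. The Wang sequence gives $H/(t-1)H\cong\Z^{n-1}$.

For $\gamma\in\pi$, let $x(\gamma)\in H$ be the class of $\gamma\gamma_0^{-\nu(\gamma)}$. Then
\[
x(\gamma\delta)=x(\gamma)+t^{\nu(\gamma)}x(\delta).
\]
Consider a flat $X$ with $m$ elements, and write $x_i=x(\gamma_i)$ for its local meridians. The relation $z_X\gamma_i=\gamma_iz_X$ becomes
\begin{equation}\label{local}
(t^m-1)x_i=(t-1)\sum_{j=1}^mt^{j-1}x_j .
\end{equation}
In particular,
\begin{equation}\label{difference}
(t^m-1)(x_i-x_j)=0 .
\end{equation}

The polynomial $\Theta$ of the introduction is the least common multiple of the $t^m-1$ with $m\leq5$. With $m_0$ as in Theorem~\ref{general}, fix $c\geq2$ such that $2^{c+1}\geq m_0$, and put $N=5\cdot6^c$.

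\begin{theorem}\label{integral}
Let $\A$ be a complex arrangement of rank at least three.
\begin{enumerate}
\item Over any field $R$, the eigenvalues of $h_*$ on $H_1(F,R)$ have order at most five.
\item $\Theta(h_*)=0$ on $H_1(F,\Z[1/6])$.
\item $h_*^N$ is the identity on $H_1(F,\Z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f\in\Lambda$ be a multiple of $\Theta$, and let $\fm$ be a maximal ideal of $\Lambda$ with $(fH)_\fm\neq0$. The field $k=\Lambda/\fm$ is finite; let $p$ be its characteristic. Choose a surjection of $\Lambda$-modules $\psi\colon fH\to k$, and define $\theta\colon H\to k$ by $\theta(y)=\psi(fy)$. Then $\theta$ is surjective, and
\begin{equation}\label{kill}
\theta(y)=0\quad\text{whenever $y$ is annihilated by a divisor of $f$ in $\Lambda_\fm$.}
\end{equation}
Let $\zeta\in k$ be the image of $t$.

Suppose that $\zeta\neq1$. Let $\gamma\in\pi$ act on $k$ by $u\mapsto\zeta^{\nu(\gamma)}u+\theta(x(\gamma))$. This action satisfies the hypotheses of Theorem~\ref{affine}. But if $|X|\leq5$, then \eqref{difference} and \eqref{kill} show that all the local meridians of $X$ have the same image. So the local group has cyclic image, a contradiction.

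Therefore $\zeta=1$, that is, $\fm=(p,t-1)$ and $k=\F_p$. Now $\theta\circ x\colon\pi\to\F_p$ is a homomorphism. Let $\eta\in\F_p^n$ be the vector of its values on the meridians. It is not a multiple of $\sigma$, since $\theta\circ x$ is nonzero on $\ker\nu$. By \eqref{local}, $t-1$ annihilates $\sum_jt^{j-1}(x_i-x_j)$. So \eqref{kill} gives
\[
|X|\,\eta_i=\eta_X\qquad\text{for every flat $X$ and every $i\in X$}.
\]
Thus, for each flat $X$, either $\eta$ is constant on $X$, or $\sigma_X=\eta_X=0$. By Theorem~\ref{falk}, $(\sigma,\eta)$ is a resonant pair with support $\A$.

If $p^d$ is the largest power of $p$ dividing $m$, then $t^m-1$ and $t^{p^d}-1$ differ by a unit of $\Lambda_\fm$. Applying \eqref{difference} and \eqref{kill} once more, we conclude:
\begin{quote}
if $t^{p^e}-1$ divides $f$, then every polychrome flat of $(\sigma,\eta)$ has size divisible by $p^{e+1}$.
\end{quote}

Take $f=\Theta$. We may use $e=0$ when $p\geq7$, and $e=1$ when $p=5$. In either case all polychrome flats have at least seven elements, contrary to Theorem~\ref{six}. So $\Theta H$ is supported at most at $(2,t-1)$ and $(3,t-1)$. It is therefore killed by a power of $6$, which proves (2). It also follows that $\Theta$ annihilates the generalized eigenspace of every eigenvalue other than $1$, over any field. This proves (1).

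Finally take $f=t^N-1$, which is a multiple of $\Theta$. Then $fH$ too is supported at most at these two ideals. For $p=2$ or $3$ we may use $e=c$. All polychrome flats then have at least $m_0$ elements, contrary to Theorem~\ref{general}. Hence $fH=0$, which proves (3).
\end{proof}

\begin{corollary}
If $\A$ has rank at least three and $n$ is prime to $30$, then $h_*$ is the identity on $H_1(F,\Z)$, and $H_1(F,\Z)\cong\Z^{n-1}$.
\end{corollary}

\begin{proof}
The order of $t$ on $H$ divides both $n$ and $N$. So $H=H/(t-1)H$.
\end{proof}

\section{Examples}\label{examples}

We first indicate how far the results could be sharpened.

\begin{example}
The four triangles of the Hessian arrangement form the partition of a resonant pair over every field, and all polychrome flats have four elements. So the bound in Theorem~\ref{six} cannot be lowered below four. On $H_1(F,\C)$ this arrangement has eigenvalues $-1$ and $\pm\sqrt{-1}$, and the rank-three braid arrangement has eigenvalues of order three; see \cite{PS2}. So every factor of $\Theta$ is needed, except possibly the last.
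\end{example}

\begin{example}
Both hypotheses of Corollary~\ref{beta} are needed. A pencil of $p\geq3$ lines has $\beta_p=p-2$. For odd $p$, the affine plane over $\F_p$ is a matroid of rank three on which $\sigma$ and any nonconstant affine function form a resonant pair.
\end{example}

\begin{example}
The icosidodecahedral arrangement \cite{Y} has a resonant pair over $\F_2$ with blocks of sizes $n_0=10$ and $n_1=6$. There are fifteen polychrome flats, each with $a=b=2$. Here $\sum a^2=60<n_0^2$, so the larger block is dominant in the sense of the proof of Theorem~\ref{six}. Also $\sum g(b)=60>n_1^2$, so Lemma~\ref{signs} fails in characteristic two.
\end{example}

Although $\sigma$ is never resonant for $p\geq7$, exceptional resonance does occur at every such prime. Thus Theorem~\ref{six} cannot be proved by lifting to characteristic zero.

\begin{example}
Let $p\geq5$, and let $E$ be a smooth plane cubic with a flex as origin. Let $\A$ consist of the lines dual to the $p^2-1$ points of order $p$ on $E$. The flats are the sets of three distinct such points with sum zero, together with the pairs $\{x,-x\}$ and $\{x,-2x\}$.

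Let $\lambda$ and $\eta$ be the two coordinates of an isomorphism $E[p]\cong\F_p^2$. They sum to zero on the three-element flats, and they are dependent on the two-element flats. So $(\lambda,\eta)$ is a resonant pair with support $\A$, and its partition has $p+1$ blocks.

A lift to characteristic zero would have at least $p+1$ blocks. In characteristic zero every polychrome flat meets every block \cite{LY}. Since no flat has more than three elements, there is no lift.
\end{example}

We end with three problems.

\begin{problem}
Decide whether the bound in Theorem~\ref{six} can be lowered to four. This would give $\beta_5=0$, and with it the vanishing conjectured in \cite{PS2}.
\end{problem}

\begin{problem}
Decide whether $\Theta(h_*)$ vanishes on the $2$-torsion and the $3$-torsion of $H_1(F,\Z)$.
\end{problem}

\begin{problem}
Complex conjugation shows that a characteristic variety determined by the matroid must be stable under ${\bf t}\mapsto{\bf t}^{-1}$. Is the first characteristic variety of a complex arrangement over $\overline{\F}_p$ always stable under this map?
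\end{problem}

\end{document}
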